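# Onset and Height of Freak Waves in Strongly Nonlinear Random Sea States

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the nonlinear Schrödinger (NLS) equation with random JONSWAP data indicate that freak waves become more likely as the Phillips parameter $\alpha$ and the enhancement coefficient $\gamma$ grow. We prove an explicit law for this effect in the limit of large $\alpha$. The highest wave of the record keeps its initial height up to a sharply defined distance. It then climbs a staircase whose $n$th level is $1+n\sqrt2$ times that height. We find the position and the shape of every step, with no adjustable constant. In particular, the probability of a freak wave tends to one. The first large wave is an Akhmediev breather seeded by the tail of the spectrum, and it appears long before the gradient catastrophe usually invoked in this regime. The result holds both for random phases and for Gaussian amplitudes.

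---

A wave is called a freak wave when it is more than 2.2 times as high as the significant wave height $H_s$ of the surrounding sea. Onorato, Osborne, Serio and Bertone [1] integrated the NLS equation with random JONSWAP data and found that such waves become more frequent as $\alpha$ and $\gamma$ grow. They attributed this to the Benjamin–Feir instability and measured its strength by an Ursell number $Ur$. Their evidence was numerical. For weak nonlinearity there are now a theory of the kurtosis [2] and rigorous large-deviation results [3], and tail probabilities can be estimated by numerical optimization [4]. For strong nonlinearity the usual picture is that each wave group focuses, undergoes a gradient catastrophe and produces a Peregrine breather [5]. The rigorous basis of this picture is the theorem of Bertola and Tovbis for a single analytic pulse [6].

A JONSWAP sea is not analytic, however, since its spectrum decays like $f^{-5}$. The strongly nonlinear limit is known to be sensitive to analyticity [7], and small perturbations of unstable flows are known to reach order one in a logarithmic time [8]. Breathers growing from a perturbed plane wave have been described by finite-gap methods when the number of unstable modes is fixed [9], and studied numerically when they grow from noise [10]. To our knowledge, none of this work determines where the freak waves of a strongly nonlinear random sea appear, or how high they are.

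In this Letter we answer both questions for the model of Ref. [1]. The spectrum is
$$
P(f)=\frac{\alpha}{f^5}\exp\Big[-\frac54\Big(\frac{f_0}{f}\Big)^4\Big]\,\gamma^{\exp[-(f-f_0)^2/2\sigma_0^2f_0^2]},
$$
with $\sigma_0=0.07$ below the peak and $0.09$ above it. We take a periodic record of duration $T$, with $f_0T$ an integer and $f_m=m/T$. The envelope evolves with distance $x$ according to
$$
A_x+i\frac{k_0}{\omega_0^2}A_{tt}+ik_0^3|A|^2A=0,\qquad
A(0,t)=\sum_{m\ge1}\sqrt{2P(f_m)/T}\;g_m\,e^{2\pi i(f_m-f_0)t}. \tag{1}
$$
Here $k_0$ and $\omega_0=2\pi f_0$ describe the carrier. The $g_m$ are independent. They are either all uniform on the unit circle, as in Ref. [1], or all standard complex Gaussians. The solution exists for all $x$ [11].

We measure heights on the envelope, so that $H_{\max}(x)=2\max_t|A(x,t)|$ and $H_s^2=8T^{-1}\int_0^T|A|^2dt$. The latter is conserved. At fixed $\gamma$, $f_0$ and $T$, the Ursell number is proportional to $\alpha$, and the constant of proportionality will not matter.

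Our main finding is the following. Let $A_*=\max_t|A(0,t)|$, and define the distances
$$
x_n=\frac1{2k_0^3A_*^2}\,\ln\left[\frac{8^n}{\sqrt\pi\,(n-1)!}\;\frac{(f_0k_0)^4A_*^6}{\alpha}\;(\ln Ur)^{\,n-3/2}\right] \tag{2}
$$
and the step profile
$$
S(\theta)=\sqrt{\frac{\sqrt2\cosh\theta+1}{\sqrt2\cosh\theta-1}}-1\quad(\theta\le0),\qquad S(\theta)=\sqrt2\quad(\theta\ge0).
$$
Then for every fixed $K$, as $\alpha\to\infty$,
$$
\sup_{0\le x\le x_K}\left|\frac{H_{\max}(x)}{H_{\max}(0)}-1-\sum_{n=1}^KS\big(k_0^3A_*^2(x-x_n)\big)\right|\longrightarrow0\quad\text{in probability.} \tag{3}
$$

Since $H_{\max}(0)/H_s\ge1/\sqrt2$, the ratio $H_{\max}/H_s$ at $x_n$ is at least $n+1/\sqrt2-o(1)$. A freak wave is therefore present at $x_2$ with probability tending to one, and every higher threshold is passed on a later step. Moreover $A_*^2/\alpha$ does not depend on $\alpha$, so
$$
x_n\sim\frac{\ln Ur}{k_0^3A_*^2}\to0 .
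$$
The probability of a freak wave within any fixed distance thus tends to one. For the linear equation this probability does not depend on $\alpha$ at all.

The coefficient $\gamma$ enters through $A_*$. In the Gaussian case, raising $\gamma$ adds an independent centered Gaussian field to the data. By Anderson's inequality [12] this makes $A_*$ stochastically larger, so the leading-order onset distance becomes stochastically smaller.

Only the algebraic tail of the spectrum is needed, and we prove a more general statement. Consider
$$
iu_\xi+u_{\tau\tau}+2|u|^2u=0,\qquad u(0,\tau)=U(\mu\tau),\qquad U(y)=\sum_{m\in\mathbb Z}c_mg_me^{imy}. \tag{4}
$$

**Theorem.** *Suppose that $c_m\ge0$ and $m^p(c_m^2+c_{-m}^2)\to C_0\in(0,\infty)$ as $m\to\infty$, where $p>2$. Put $a=\max|U|$, $\ell=\ln(1/\mu)$ and $\Lambda=(p-1)\ell$. Define $\xi_n$ and $\theta_n$ by*
$$
4a^2\xi_n=\Lambda+\Big(n-\frac32\Big)\ln\Lambda+\ln\frac{(p-1)\,2^{p/2}\,4^n\,a^{p+1}}{\sqrt\pi\,(n-1)!\,C_0},\qquad\theta_n=2a^2(\xi-\xi_n). \tag{5}
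$$
*Then for every fixed $K$, as $\mu\to0$,*
$$
\sup_{0\le\xi\le\xi_K}\Big|a^{-1}\max_\tau|u(\xi,\tau)|-1-\sum_{n=1}^KS(\theta_n)\Big|\to0\quad\text{in probability.}
$$

To obtain (3), put $a_0^2=2\alpha T^4$, $u=\bar A/a_0$, $\xi=k_0^3a_0^2x/2$ and $\tau=k_0a_0\omega_0t/\sqrt2$. This turns (1) into (4), with $U$ independent of $\alpha$, $p=5$, $C_0=1$ and $\mu^{-1}=f_0k_0T^3\sqrt\alpha$. Then $e^\Lambda a^6=(f_0k_0)^4A_*^6/8\alpha$ and $\Lambda=2\ln Ur+O(1)$. Hence (5) agrees with (2) up to an error $o(1)$ in $\theta_n$.

The proof has three parts. We construct a family of exact breathers, show that the random solution follows this family with random parameters, and find the extremes of those parameters.

We begin with the breathers. The plane wave $e^{2i\xi}$ amplifies a modulation of frequency $\omega\in(0,2)$ at the rate
$$
\sigma(\omega)=\omega\sqrt{4-\omega^2}=2-2(\omega-\sqrt2)^2+\cdots .
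$$
Put $\nu=\sigma/\omega^2$. For $Z=(Z_0,\dots,Z_{N-1})\in\mathbb C^N$ and a function $\varphi$ analytic at $\sqrt2$, write
$$
Z[\varphi]=\sum_{j<N}\varphi^{(j)}(\sqrt2)\,Z_j/j! .
$$
Later $Z_j$ will be the $j$th spectral moment, about $\sqrt2$, of the amplified modulation. Define two linear vector fields on $\mathbb C^N$ by
$$
\mathcal TZ_j=Z[-i\omega(\omega-\sqrt2)^j],\qquad\mathcal XZ_j=Z[\sigma(\omega)(\omega-\sqrt2)^j].
$$
Let $s_1\ge s_2\ge\cdots$ be the singular values of the Hankel matrix $(Z_{i+j})_{0\le i,j<N}$, whose entries with $i+j\ge N$ are set to zero.

**Lemma 1.** *For each $N$ there is a smooth function $G:\mathbb C^N\to\mathbb C$ with the following properties.*

*(a) $i\mathcal XG+\mathcal T^2G+2(|G|^2-1)G=0$. The functions $G$, $\mathcal XG$, $\mathcal TG$, $\mathcal T^2G$ are bounded, and so is each of their derivatives.*

*(b) $G=1+\operatorname{Re}Z_0+i\operatorname{Re}Z[\nu]+O(|Z|^2)$.*

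*(c) For $1\le n\le N$, the supremum of $|G|$ over the set where $|Z_{n-1}|\le2^{n/2}e^\theta$ and $Z_j=0$ for $j\ge n$ equals $1+(n-1)\sqrt2+S(\theta)$.*

*(d) If $n<N$ and $s_{n+1}\to0$ along a sequence, then $\limsup|G|\le1+n\sqrt2$. Also $\limsup(|\mathcal TG|+|\mathcal T^2G|)\le C_n$, where $C_n$ does not depend on $N$.*

The solutions in question are the degenerate Akhmediev breathers [13,14]. The additivity of their peak heights is known [15], and our description by subspaces follows the Grassmannian model of loop groups [16]. What we need in addition is the calibration in (c) and the control of unbounded parameters in (d).

*Proof.* The Lax pair of (4) is
$$
\psi_\tau=\begin{pmatrix}\lambda&u\\-\bar u&-\lambda\end{pmatrix}\psi,\qquad
\psi_\xi=i\begin{pmatrix}2\lambda^2+|u|^2&2\lambda u+u_\tau\\\bar u_\tau-2\lambda\bar u&-2\lambda^2-|u|^2\end{pmatrix}\psi .
$$
Put $z=(\sqrt2\lambda-1)/(\sqrt2\lambda+1)$. Let $\psi(z)$ be a solution that is analytic and nonzero at $z=0$, and let $\Pi$ be the orthogonal projector onto $\psi(0)$. The Darboux transformation [17] states that $u+2\sqrt2\,\Pi_{12}$ solves the NLS equation, and that $D=\Pi+z^{-1}(1-\Pi)$ maps solutions of the old Lax pair to solutions of the new one. The vector $D\psi$ is again analytic and nonzero at $z=0$, so the step can be repeated.

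Let $\mathcal R_N$ be the polynomials modulo $z^N$, with $1,z,\dots,z^{N-1}$ orthonormal. For a subspace $W\subset\mathcal R_N^2$ with orthonormal basis $\phi_i$, define the $2\times2$ matrix $Q(W)=\sum_i\phi_i(1)\phi_i(1)^\dagger$. The entry $Q_{12}$ is a matrix element of the projector onto $W$ between two orthogonal vectors of norm $\sqrt N$. Subtracting half the identity from that projector gives
$$
|Q_{12}|\le N/2. \tag{6}
$$

Suppose that $W$ contains $z^{N-1}e$, and that all its elements have constant term parallel to $e$. Let $\Pi$ project onto $e$. As a map from $W$ to $\mathcal R_{N-1}^2$, $D$ kills $z^{N-1}e$. On the orthogonal complement of that vector it preserves both norms and values at $z=1$. Hence
$$
Q(W)=\Pi+Q(DW). \tag{7}
$$
By induction, $N$ Darboux steps produce the solution $u+2\sqrt2\,Q_{12}(\mathcal R_N\psi)$.

Now take $u=e^{2i\xi}$ and put $\omega=2\sqrt{1-\lambda^2}$. Up to a scalar factor and the matrix $\operatorname{diag}(e^{i\xi},e^{-i\xi})$, the Lax pair is solved by
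$$
\psi=e_++re_-,\qquad e_\pm=(1,\,-\lambda\pm i\omega/2)^{\mathsf T},\qquad r=r_0(z)e^{-i\omega\tau+\sigma\xi},
$$
with $r_0$ arbitrary. Define
$$
F_N(W)=i^N\big(1+2\sqrt2\,Q_{12}(W)\big),\qquad W_r=\mathcal R_N(e_++re_-),\qquad G=F_N(W_r).
$$
Then $e^{2i\xi}G$ solves the NLS equation. The function $F_N$ is smooth on the compact manifold of $N$-dimensional subspaces. Translations of $r$, $\tau$ and $\xi$ extend to smooth flows on this manifold, so all derivatives along them are bounded.

The step with $e=e_+(0)$ multiplies the plane wave by $-i$. Therefore $\tilde D=\operatorname{diag}(i,1)D$ satisfies $\tilde De_+=\beta_+e_+$ and $\tilde De_-=z^{-1}\beta_-e_-$, with $\beta_\pm$ analytic. At $z=0$ we have $|\beta_-|=|(1-\Pi)e_-|/|e_-|=1/\sqrt2$. Taking determinants gives $\beta_+\beta_-=i$. Whenever (7) applies with this $e$, it yields the reduction
$$
F_N(W)=F_{N-1}(\tilde DW). \tag{8}
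$$
For $W=W_r$ with $r(0)=0$, the reduction replaces $r$ by $z^{-1}(\beta_-/\beta_+)r$, where $|\beta_-/\beta_+|=1/2$ at $z=0$. In particular $G=1$ at $r=0$.

For $N=1$, direct substitution gives the Akhmediev breather [13]:
$$
G=\frac{2-|Z_0|^2+2i\operatorname{Re}Z_0}{2+|Z_0|^2-2\operatorname{Re}Z_0},\qquad Z_0=-(1+i)r. \tag{9}
$$
On the circle $|r|=e^\theta$ its modulus is largest when $Z_0>0$, and there it equals $1+S(-|\theta|)$.

For general $N$, write $G=1+\operatorname{Re}L(r)+i\operatorname{Re}L'(r)+O(|r|^2)$ with complex linear functionals $L$ and $L'$. The linearized NLS equation requires $L(\sigma r)=L'(\omega^2r)$, so $L'(r)=L(\nu r)$. Set
$$
Z_j=L\big((\omega-\sqrt2)^jr\big).
$$
By (8) and (9), $|L(z^{N-1})|=\sqrt2\cdot2^{1-N}\ne0$. Also $|d\omega/dz|=2\sqrt2$ at $z=0$. Thus $r\mapsto Z$ is an isomorphism, and (a) and (b) follow.

For (c), the condition $Z_j=0$ for $j\ge n$ means that $r=yz^{N-n}+\cdots$ for some $y\in\mathbb C$. Applying (8) $N-n$ times leaves a problem of order $n$, with a new $r$ satisfying $|r(0)|=2^{n-N}|y|$. Hence
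$$
|Z_{n-1}|=(2\sqrt2)^{n-1}\sqrt2\;2^{1-N}|y|=2^{n/2}|r(0)|.
$$
Apply (7) once more, now with $e=\psi(0)$:
$$
i^{-n}G=\big(1+2\sqrt2\,\Pi_{12}\big)+2\sqrt2\,Q_{12}(\mathcal R_{n-1}D\psi).
$$
By (9), the largest modulus of the first term over $|r(0)|\le e^\theta$ is $1+S(\theta)$. By (6), the second has modulus at most $(n-1)\sqrt2$.

The higher coefficients of $r$ are free. We may therefore arrange that $\psi$ is proportional to $e+y'ze^\perp$ for any $y'\in\mathbb C$. Then $Q(\mathcal R_{n-1}D\psi)$ is $n-1$ times the projector onto $e+y'e^\perp$. The second term can thus approach any complex number of modulus $(n-1)\sqrt2$. This proves (c).

For (d), the Hankel matrix represents the bilinear form $(y,y')\mapsto L(ryy')$ on $\mathcal R_N$. Up to fixed invertible factors, it is the matrix of multiplication by $r$. Let $W$ be any limit of the subspaces $W_r$. Since $s_{n+1}\to0$, the space $W\cap\mathcal R_Ne_+$ has dimension at least $N-n$. It is invariant under multiplication by $z$, so it contains $z^n\mathcal R_Ne_+$.

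The identity $\det(\phi,\phi')=0$ modulo $z^N$ holds on every $W_r$, and hence on $W$. Taking $\phi'=z^ne_+$ gives
$$
z^n\mathcal R_Ne_+\subset W\subset\mathcal R_Ne_++z^{N-n}\mathcal R_Ne_- .
$$
When $N>n$, these inclusions allow (8) to be applied, and $\tilde DW$ satisfies them with $N-1$ in place of $N$. We can therefore reduce to order $n$, where (6) gives $|F_n|\le1+n\sqrt2$. Translation in $\tau$ preserves the inclusions and commutes with $\tilde D$. The $\tau$-derivatives of $F_N$ at $W$ are thus derivatives of $F_n$, which are bounded in terms of $n$ alone. ∎

We turn to the random solution. Below, $C$ and $c$ denote positive constants independent of $\mu$. Fix $0<\kappa<\min(1,p/2-1)$, so that $\sum(1+|m|)^\kappa c_m|g_m|<\infty$ almost surely. Let $h=\mu^\eta$, where $\eta>0$ will be chosen small. Let $v(\tau)$ be the part of $U(\mu\tau)$ with frequencies $\omega=\mu m$ in $[-h,h]$. Outside an event of arbitrarily small probability, $C^{-1}\le a\le C$, $\max|v|=a+O(\mu^c)$, and
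$$
|v(\tau)-v(\tau')|\le C|\mu(\tau-\tau')|^\kappa,\qquad|\partial_\tau^jv|\le C\mu^\kappa h^{j-1}\quad(j\ge1). \tag{10}
$$

Replacing $a$ by $\max|v|$ changes each $\theta_n$ by $o(1)$. We make this replacement and condition on $v$. The scaling symmetry of the NLS equation sends $(a,\mu,C_0)$ to $(1,\mu/a,C_0/a^2)$ and preserves the $\theta_n$ up to $o(1)$. We may therefore assume that $a=\max|v|=1$. Put
$$
b_0=v\,e^{2i|v|^2\xi},\qquad\delta=\mu^{(p-1)/2},\qquad\rho(\xi)=\delta e^{2\xi}.
$$
The remaining modes are independent of $v$ and have variances at most $C\mu\delta^2|\omega|^{-p}$.

We shall repeatedly bound fields $Y(\xi,\tau)$ that are linear in at most $\mu^{-C}$ of the remaining $g_m,\bar g_m$, with coefficients whose derivatives are at most $\mu^{-C}$. The moment generating function of $\operatorname{Re}(e^{i\phi}Y)$ is at most that of a Gaussian with the same variance. For uniform phases this follows from $I_0(y)\le e^{y^2/4}$. A union bound over a polynomially fine grid then gives, with probability tending to one,
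$$
|Y|\le C\sqrt\ell\,(\mathbb E|Y|^2)^{1/2}+\mu^{C'}\qquad\text{for all }\tau\text{ and }0\le\xi\le\Lambda. \tag{11}
$$
Here $C'$ can be prescribed. We work on the intersection of finitely many such events.

To compare solutions we use the norm of the modulation space $M^{\infty,1}$ (see, e.g., Ref. [18]). Let $\chi$ be a smooth even function supported in $[-1,1]$, with $\sum_j\chi(\omega-j)=1$. Let $\Delta_j$ be the Fourier multiplier $\chi(\omega-j)$, and set $\|f\|=\sum_j\|\Delta_jf\|_\infty$. The standard properties are
$$
\|f\|_\infty\le\|f\|\le C\|f\|_{C^2},\qquad\|fg\|\le C\|f\|\|g\|,\qquad\|e^{i\xi\partial_\tau^2}f\|\le C\|f\|\quad(|\xi|\le1).
$$
By Picard iteration, the solution stays in this space as long as its norm is bounded. The next lemma shows that errors grow at no more than the maximal Benjamin–Feir rate.

**Lemma 2.** *If $id_\xi+d_{\tau\tau}+4|b_0|^2d+2b_0^2\bar d=0$, then*
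$$
\|d(\xi)\|\le C\sqrt\ell\,e^{2(\xi-\xi_0)}\|d(\xi_0)\|\qquad(0\le\xi_0\le\xi\le\Lambda).
$$

*Proof.* Put $d_j=\Delta_jd$ and $B_j=\sup_y\|e^{-|\tau-y|/\ell}d_j\|_{L^2(\mathbb R)}$. The function $e^{-ij\tau}d_j$ is reproduced by convolution with a fixed Schwartz function. Hence $\|d_j\|_\infty\le CB_j\le C\sqrt\ell\|d_j\|_\infty$, and the weighted norm of $(\partial_\tau-ij)d_j$ is at most $CB_j$. We have
$$
i\partial_\xi d_j+\partial_\tau^2d_j+4|b_0|^2d_j+2b_0^2\,\overline{d_{-j}}=E_j,
$$
where $E_j$ consists of commutators of $\Delta_j$ with $|b_0|^2$ and $b_0^2$. Two integrations by parts in the convolution formula give
$$
\|[\Delta_j,f]d_m\|_\infty\le C\,\frac{\|f'\|_\infty+\|f''\|_\infty}{1+(j-m)^2}\,\|d_m\|_\infty .
$$
So (10) implies $\sum_j\|E_j\|_\infty\le\mu^c\|d\|$.

Use the moving weight $\varrho=e^{-|\tau-y-2j\xi|/\ell}$. In $\frac d{d\xi}\int\varrho^2|d_j|^2$, the dispersion and the motion of the weight together contribute $2\int(\varrho^2)_\tau\operatorname{Im}[\bar d_j(\partial_\tau-ij)d_j]$. The real potential contributes nothing. Since $|b_0|\le1$,
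$$
\frac d{d\xi}\|\varrho d_j\|_2\le\frac C\ell B_j+2B_{-j}+\sqrt\ell\,\|E_j\|_\infty .
$$
Integrate, take the supremum over $y$, and sum over $j$. Gronwall's inequality shows that $\sum_jB_j$ grows at rate at most $2+C/\ell$. ∎

Write $\mathcal E[V]=iV_\xi+V_{\tau\tau}+2|V|^2V$ for the residual of an approximate solution $V$. As long as $\|V-b_0\|$ and $\|u-V\|$ are at most $\ell^{-2}$, the difference $d=u-V$ obeys the equation of Lemma 2 with a forcing of norm at most $\|\mathcal E[V]\|+C\ell^{-2}\|d\|$. Duhamel's formula and Gronwall's inequality give
$$
\frac{\|d(\xi)\|}{\rho(\xi)}\le C\sqrt\ell\left(\frac{\|d(\xi_0)\|}{\rho(\xi_0)}+\int_{\xi_0}^\xi\frac{\|\mathcal E[V]\|}{\rho}\right). \tag{12}
$$
In each application this yields $\|d\|=o(\ell^{-2})$, so the assumption on $d$ persists by continuity.

We now follow the linear stage. Fix a large integer $M$ and define $\xi'$ by $\rho(\xi')=\ell^{-M}$. Multiplicative constants may depend on $M$, and later on $N$. Exponents written $\ell^C$ will depend on neither.

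Treat $v$ for a moment as a constant. Let $\tilde w$ solve
$$
i\tilde w_\xi+\tilde w_{\tau\tau}+2|v|^2\tilde w+2v^2\bar{\tilde w}=0,
$$
with the modes $h<|\omega|\le1/h$ of the data as its initial value. Each sideband pair evolves by $e^{\xi\mathsf A}$, where
$$
\mathsf A=i\begin{pmatrix}2|v|^2-\omega^2&2v^2\\-2\bar v^2&\omega^2-2|v|^2\end{pmatrix},\qquad\mathsf A^2=\omega^2(4|v|^2-\omega^2).
$$
This exponential and its first four derivatives in $v,\bar v$ are bounded by
$$
\ell^C(1+|\omega|)^C\exp\Big[\xi\operatorname{Re}\sqrt{\omega^2(4|v|^2-\omega^2)}\Big].
$$
The growth rate is at most 2, and it is at most 1 unless $1/2<|\omega|<2$. Now substitute $v=v(\tau)$ and set $w=e^{2i|v|^2\xi}\tilde w$. By (11),
$$
\|w\|_{C^2}\le\ell^C(\rho+h^{-C}\delta e^\xi).
$$
The function $w$ solves the equation of Lemma 2, apart from terms in which a derivative falls on $v$. By (10) and (11), these have $C^2$ norm at most $\mu^\kappa h^{-C}\ell^C\rho$. We fix $\eta$ so small that the factors $h^{-C}$ here are at most $\mu^{-\kappa/4}$.

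The background must be corrected so that its own residual is much smaller than $\delta$. Set $b=b_0+b_1+\dots+b_J$ with $b_j(0)=0$ for $j\ge1$, and solve (4) order by order in the number of $\tau$-derivatives. Each $b_j$ obeys a linear ordinary differential equation governed by $\mathsf A$ at $\omega=0$, where $\mathsf A^2=0$. So $e^{-2i|v|^2\xi}b_j$ is a polynomial in $\xi$, $v$, $\bar v$ and their derivatives, with $2j$ derivatives in each monomial. Every monomial of $\mathcal E[b]$ has at least $2J+2$ derivatives. For a large fixed $J$, (10) gives $\|\mathcal E[b]\|\le\mu^c\delta$ and $\|b-b_0\|\le\mu^\kappa\ell^C$. Altogether,
$$
\|\mathcal E[b+w]\|\le\mu^c\rho+\ell^C\rho^2\qquad(0\le\xi\le\xi').
$$

The initial error consists of the modes with $|\omega|>1/h$. By Bernstein's inequality, the supremum of its $j$th block is controlled by its values at $O(1/\mu)$ points. That supremum therefore has expectation at most $C\sqrt\ell\,\delta|j|^{-p/2}$. Since $p>2$, the initial error has norm at most $\mu^c\delta$ with probability tending to one. For large $M$, (12) now gives
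$$
\|u-b_0\|=o(1)\ \text{ on }[0,\xi'],\qquad\|(u-b_0-w)(\xi')\|\le\ell^{C-2M}. \tag{13}
$$
Every $\theta_n$ tends to $-\infty$ on $[0,\xi']$, so the theorem holds there.

On the remaining interval $[\xi',\xi_K]$ we have $4\xi=\Lambda+O(\ln\ell)$. Here we define the breather parameters. Let $\chi_1(|v|)$ be a smooth cutoff with values in $[0,1]$, equal to 0 for $|v|\le0.9$ and to 1 for $|v|\ge0.95$. With $\omega=\mu m$ and $\tilde\omega=\omega/|v|$, set
$$
Z_j=\chi_1\sum_{1\le\omega\le3/2}\zeta_m\,(\tilde\omega-\sqrt2)^j\,e^{-i\omega\tau+|v|^2\sigma(\tilde\omega)\xi}, \tag{14}
$$
$$
\zeta_m=\frac12\Big(1-\frac i{\nu(\tilde\omega)}\Big)\frac{c_{-m}g_{-m}}v+\frac12\Big(1+\frac i{\nu(\tilde\omega)}\Big)\frac{c_m\bar g_m}{\bar v}.
$$
The number $\zeta_m$ is the growing component of the $m$th sideband pair. That component contributes
$$
\big(1+i\nu(\tilde\omega)\big)\operatorname{Re}\big[\zeta_me^{-i\omega\tau+|v|^2\sigma(\tilde\omega)\xi}\big]
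$$
to $w/b_0$.

For $|v|\ge1-\ell^{-1/2}$, Laplace's method gives
$$
\mathbb EZ_i\bar Z_j=e^{4(|v|^2-1)\xi}\;\frac{C_0\,\rho^2}{2^{p/2+1}}\sqrt{\frac\pi\Lambda}\;(2\Lambda)^{-(i+j)/2}\big(\mathsf m_{i+j}+o(1)\big), \tag{15}
$$
where $\mathsf m_j$ are the moments of a standard real Gaussian. For smaller $|v|$ the variances are reduced by a factor $e^{-c\sqrt\ell}$. By (5), $e^{\theta_n}$ is comparable to $\rho\,\ell^{3/4-n/2}$. Hence (11) yields
$$
|Z_j|\le Ce^{\theta_{j+1}}. \tag{16}
$$
The same bound holds for any fixed number of derivatives. It also holds if $(\tilde\omega-\sqrt2)^j$ in (14) is replaced by a smooth weight vanishing to order $j$ at $\sqrt2$.

Every term of an $n\times n$ minor of the Hankel matrix is a product of $n$ entries whose indices sum to at least $n(n-1)$. Since $\theta_{j+1}=\theta_j-\frac12\ln\ell+O(1)$, we deduce from (16) that
$$
s_n^{\,n}\le s_1s_2\cdots s_n\le Ce^{n\theta_n}. \tag{17}
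$$

Take $N=4M+8K+4$ and $V=b_0\,G(Z)$. We claim that, for $M$ large,
$$
\sup_{\xi'\le\xi\le\xi_K}\|u-V\|\to0. \tag{18}
$$
By (16), $Z$ and its derivatives are $O(\ell^K)$. Taylor expansion of the weights in (14) gives
$$
Z_\tau=|v|\mathcal TZ+O(\ell^{K-N/2}),\qquad Z_\xi=|v|^2\mathcal XZ+O(\ell^{K-N/2})
$$
in $C^3$. Terms in which a derivative falls on $v$ are $O(\mu^c)$. Lemma 1(a) cancels the leading terms of $\mathcal E[V]$, leaving
$$
\|\mathcal E[V]\|_{C^2}\le C\ell^{4K-N/2}=o(\ell^{-2M}).
$$

The parts of $w$ omitted from (14) grow at rate at most $1.99$, and they are $O(\mu^c)$ at $\xi'$. So Lemma 1(b) and (13) give $\|(u-V)(\xi')\|\le\ell^{C-2M}$.

Define $\xi''$ by $\rho(\xi'')=\ell^{-3}$. On $[\xi',\xi'']$ we have $\|V-b_0\|\le\ell^{-2}$, and (12) gives $\|u-V\|\le\ell^{C-M}$ there.

The last interval $[\xi'',\xi_K]$ has length at most $(K+3)\ln\ell$. On it, (17) shows that $s_{K+1}\to0$ uniformly. Lemma 1(d) then bounds $\|V\|_{C^2}$, for small $\mu$, by a constant that depends only on $K$. Gronwall's inequality on successive unit intervals multiplies the error by at most $\ell^{C(K)}$, where $C(K)$ is independent of $M$ and $N$. Choosing $M$ large proves (18).

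It remains to find the maximum of $|V|=|v||G(Z)|$. Let $\mathrm{He}_j$ be the monic Hermite polynomials for the standard Gaussian, and put
$$
Y_n=(2\Lambda)^{-(n-1)/2}\,Z\big[\mathrm{He}_{n-1}\big(\sqrt{2\Lambda}\,(\omega-\sqrt2)\big)\big]=Z_{n-1}+O(\ell^{-1})\sum_{j<n-1}|Z_j| .
$$
By (15), $Y_n$ is asymptotically the part of $Z_{n-1}$ that is uncorrelated with $Z_0,\dots,Z_{n-2}$. The mean square of $\mathrm{He}_{n-1}$ is $(n-1)!$, so (15) and (5) give
$$
\mathbb E|Y_n|^2\le(1+o(1))\,2^ne^{2\theta_n}/\ell, \tag{19}
$$
with asymptotic equality where $|v|=1$. This identity is the source of the constant in (5).

We first prove the upper bound. Fix $\epsilon>0$. The law of $Y_n$ is rotation invariant, so
$$
\mathbb P\big(\operatorname{Re}(e^{i\phi}Y_n)>y\big)\le\exp\big(-y^2/\mathbb E|Y_n|^2\big).
$$
By (16), $e^{-\theta_n}Y_n$ has bounded derivatives. Take a union bound over finitely many directions $\phi$ and over a grid of mesh $1/\ell$, which has $O(e^\ell\ell^3)$ points. With probability tending to one, we obtain
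$$
|Y_n|\le2^{n/2}e^{\theta_n+\epsilon}\quad\text{everywhere, for all }n\le K. \tag{20}
$$

Take any sequence $\mu\to0$, with realizations in the good events and arbitrary points $(\xi,\tau)$. Pass to a subsequence along which every $\theta_j$, and also $s_1$, has a finite or infinite limit. If all $\theta_j\to-\infty$, then $Z\to0$ and $G\to1$. Otherwise let $n$ be the largest index with $\theta_n\to\theta>-\infty$. The staircase $1+\sum_jS(\theta_j)$ then tends to $1+(n-1)\sqrt2+S(\theta)$. There are three cases.

- If $\theta=+\infty$, then $s_{n+1}\to0$ by (17), and Lemma 1(d) gives $\limsup|G|\le1+n\sqrt2$.
- If $\theta$ is finite and $s_1\to\infty$, then (17) forces $n\ge2$ and $s_n\to0$. Hence $\limsup|G|\le1+(n-1)\sqrt2$.
- If $\theta$ is finite and $s_1$ is bounded, then $Z$ is bounded and $Z_{n-1}-Y_n\to0$. Also $Z_j\to0$ for $j\ge n$. Lemma 1(c) and (20) give $\limsup|G|\le1+(n-1)\sqrt2+S(\theta+\epsilon)$.

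Since $|v|\le1$ and $\epsilon$ is arbitrary, the upper bound follows.

For the lower bound, fix a large $R$, a small $\epsilon$, and a distance $\xi\in[\xi',\xi_K]$. If $\theta_1<-R$, then $|G|\ge1-Ce^{-R}$, which suffices. Otherwise let $n$ be the largest index with $\theta_n\ge-R$. By (16), $|Z_j|\le Ce^{-R}$ for $j\ge n$. By Lemma 1(c) there is a target $Z^*$, with $Z_j^*=0$ for $j\ge n$, such that
$$
|Z^*_{n-1}|\le2^{n/2}e^{\theta_n-\epsilon},\qquad|G(Z^*)|\ge1+(n-1)\sqrt2+S(\theta_n)-C\epsilon .
$$
Since $S$ is Lipschitz and is constant on $[0,\infty)$, the target can be taken from a finite list independent of $\mu$. We must show that $(Z_0,\dots,Z_{n-1})$ visits a small fixed ball $\mathcal B$ around the target at a point where $|v|$ is close to 1.

Let $I$ be an interval of length $\mu^{-1+\epsilon/2}$ centered at a maximum of $|v|$. By (10) and (11), freezing $v$ at the center changes $Z$ by $o(1)$ on $I$. The frozen process is stationary in $\tau$. Let $q$ be the probability that it lies in $\mathcal B$ at a given point.

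Suppose first that the $g_m$ are Gaussian. Divide each coordinate by its standard deviation. By (15), the covariance matrix then has a positive definite limit. On $\mathcal B$, the first $n-1$ normalized coordinates are $O(1)$ and the last is $O(\sqrt\ell)$. The exponent of the density is therefore
$$
-|Z_{n-1}|^2/\mathbb E|Y_n|^2+o(\ell),
$$
and its prefactor is $e^{o(\ell)}$. If $\mathcal B$ is small enough, the equality case of (19) gives $q\ge\mu^{1-\epsilon}$.

As a function of the lag, each normalized covariance is a Fourier series whose coefficients are $O(\mu\sqrt\ell)$ and have absolute sum $O(1)$. By Parseval's identity, its squared integral over a period is $O(\sqrt\ell)$. All these covariances are thus at most $\ell^{-2}$, except on a set of lags of measure $O(\ell^{9/2})$. At every other lag, the joint density on $\mathcal B\times\mathcal B$ is $1+O(1/\ell)$ times the product density.

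Let $X$ be the measure of the set of $\tau\in I$ at which the process lies in $\mathcal B$. Then
$$
\mathbb P(X=0)\le\frac{\operatorname{Var}X}{(\mathbb EX)^2}\le\frac{C\ell^{9/2}}{q|I|}+\frac C\ell\le\frac{C'}\ell . \tag{21}
$$

For uniform phases we use Zaitsev's theorem [19]. Consider a sum of independent centered random vectors, each of norm at most $B$, and the Gaussian vector with the same covariance. The probability that either one lies in a Borel set is at most the probability that the other lies in the $y$-neighborhood of that set, plus $Ce^{-y/(CB)}$. The constant depends only on the dimension.

Apply this to the one-point and two-point laws of the frozen process, with $B\le\mu^{1/3}$ and $y=\mu^{1/4}$. The additive error is smaller than any power of $\mu$. The logarithm of the one-point Gaussian density has gradient $O(\ell)$ near $\mathcal B$. Changing the radius of $\mathcal B$ by $\mu^{1/4}$ therefore changes its Gaussian probability by a factor $1+O(\ell\mu^{1/4})$. So (21) holds in this case too.

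Finally, apply (21) on a grid of distances with mesh $\epsilon$. The grid has $O(\ln\ell)$ points, so with probability tending to one the ball is visited at all of them. Between grid points, $\partial_\xi G(Z)=|v|^2\mathcal XG+o(1)$ is bounded. Letting $\epsilon$ and the radius of $\mathcal B$ tend to zero, and $R\to\infty$, proves the lower bound and the theorem. ∎

The proof also gives the shape of the first large wave. Let $\tau_*$ maximize $|u(\xi_1,\cdot)|$, and use (18) with $K=2$. At $(\xi_1,\tau_*)$, the parameter $Z_0$ is bounded and all the others tend to zero. Since $|u|\to1+\sqrt2$ there, (9) forces $|v|\to1$ and $Z_0\to\sqrt2$. The equations for $Z_\tau$ and $Z_\xi$ then give, in the units $a=1$,
$$
|u(\xi_1+\xi,\tau_*+\tau)|^2\longrightarrow\frac{\cos^2\sqrt2\tau+2\sinh^22\xi}{(\sqrt2\cosh2\xi-\cos\sqrt2\tau)^2}
$$
in probability, uniformly on bounded sets. This is the Akhmediev breather of maximal growth rate, with amplification $1+\sqrt2$ rather than the Peregrine value 3. In units of $(k_0^3A_*^2)^{-1}$ it appears at a distance of order $\ln Ur$. The gradient catastrophe of a smooth group needs a distance of order $Ur^{1/2}$. For spectra with the algebraic tails considered here, sideband growth therefore comes first when the nonlinearity is strong enough.

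The result has limits that should be kept in mind. It is asymptotic, and the steps separate slowly: their spacing in the same units is about $\frac12\ln\ln Ur$. We claim neither quantitative accuracy nor monotonicity in $\alpha$ at the moderate Ursell numbers of Ref. [1]. As $\alpha\to\infty$ with a fixed JONSWAP shape, the NLS equation also ceases to describe water waves, so (3) is a statement about that model. The general theorem applies equally when $Ur$ is made large by narrowing a spectrum with algebraic tails at small fixed steepness. In either case the spectrum must not be truncated below the unstable band.

We have also kept $K$ fixed and the sea unidirectional. It remains open how the staircase merges into developed integrable turbulence when $n$ grows with $Ur$, and whether it survives directional spreading.
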